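\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Oscillatory integral operators with $C^1$ phases]{Sharp estimates for oscillatory integral operators with one spatial derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sharp range of $L^p$ estimates for H\"ormander-type operators is obtained, in every dimension and for every signature, for phases which are smooth in the frequency variable but only $C^1$ in the spatial variable. This is the least spatial regularity at which H\"ormander's hypotheses can be stated pointwise. The exponents coincide with those found for smooth phases by Guth, Hickman and Iliopoulou and by Hickman and Iliopoulou. The proof uses neither wave packets nor polynomial partitioning. Level sets are instead covered by Lipschitz graphs, and the interaction of two graphs is estimated by a factorisation modelled on the fast Fourier transform.
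\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Let $n\geq 2$, put $d:=n-1$ and let $U\subseteq\R^n$ and $\Omega\subseteq\R^d$ be open. A function $\phi\colon U\times\Omega\to\R$ will be called a \emph{$C^1$ phase} if $\partial_\omega^\alpha\phi$ and $\partial_z\partial_\omega^\alpha\phi$ exist and are continuous for every multi-index $\alpha$. No modulus of continuity is prescribed. H\"ormander's conditions involve a single $z$-derivative, so they make sense for such phases:
\begin{itemize}
\item[H1)] The matrix $\partial^2_{\omega z}\phi(z;\omega)$ has rank $d$ at every point.
\item[H2)] If $G(z;\omega_0)$ is a unit normal at $\omega_0$ to the hypersurface $\omega\mapsto\partial_z\phi(z;\omega)$, then
\[
\partial^2_{\omega\omega}\langle\partial_z\phi(z;\omega),G(z;\omega_0)\rangle|_{\omega=\omega_0}
\]
is invertible for all $(z;\omega_0)\in U\times\Omega$.
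\end{itemize}
The \emph{index} of an invertible symmetric matrix is the smaller of its numbers of positive and negative eigenvalues. The phase has index $m$ if the matrix in H2) has index $m$ everywhere. Thus $0\leq m\leq d/2$, and positive-definite phases have index $0$. Given $a\in C_c^\infty(U\times\Omega)$ and $\lambda\geq1$, define
\[
T^\lambda f(z):=\int e^{i\lambda\phi(z/\lambda;\omega)}a(z/\lambda;\omega)f(\omega)\ud\omega,
\]
and let
\[
p(n,m):=\begin{cases}
2\cdot\dfrac{3n+1-2m}{3n-3-2m}&\text{if $n$ is odd,}\\[8pt]
2\cdot\dfrac{3n+2-2m}{3n-2-2m}&\text{if $n$ is even.}
\end{cases}
\]

\begin{theorem}\label{main}
Let $\phi$ be a $C^1$ phase of index $m$ satisfying \textup{H1)} and \textup{H2)}. If $p>p(n,m)$, then
\begin{equation}\label{main estimate}
\|T^\lambda f\|_{L^p(\R^n)}\leq C_{p,\phi,a}\|f\|_{L^p(\Omega)}\qquad\text{for all $\lambda\geq1$.}
\end{equation}
For $p=p(n,m)$ the same holds with an additional factor $C_\varepsilon\lambda^\varepsilon$, for every $\varepsilon>0$.
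\end{theorem}

The range is sharp for all $n$ and $m$. A simple example covered by the theorem is
\[
\phi(x,t;\omega)=x\cdot\omega+\frac12\int_0^t\langle b(s)\omega,\omega\rangle\ud s,
\]
where $b$ is any continuous family of invertible symmetric matrices. This phase gives the solutions of a Schr\"odinger equation with merely continuous time-dependent coefficients.

Theorem~\ref{main} is deduced from a global, scale-invariant statement. Write $z=(x,t)\in\R^d\times\R$, let $I:=[-\frac12,\frac12]^d$ and $I^*:=[-2,2]^d$, and fix a diagonal $d\times d$ matrix $\A$ of index $m$ with diagonal entries $\pm1$. Put
\[
\phi_0(z;\omega):=x\cdot\omega+\tfrac12t\,\A\omega\cdot\omega .
\]
Let $\Phi(\eta,N)$ be the class of real phases $\phi=\phi_0+\psi$ on $\R^n\times I^*$ for which $\psi(z;\cdot)\in C^N(I^*)$ and
\[
\|\psi(z;\cdot)-\psi(z';\cdot)\|_{C^N(I^*)}\leq\eta|z-z'|\qquad\text{for all $z,z'\in\R^n$.}
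\]
Here the $C^N$ norm is the largest supremum of a partial derivative of order at most $N$. For $\phi\in\Phi(\eta,N)$ write
\[
Tf(z):=\int_Ie^{i\phi(z;\omega)}f(\omega)\ud\omega .
\]

\begin{theorem}\label{stable}
For every $p>p(n,m)$ there exist $\eta>0$, $N$ and $C$, depending only on $n$ and $p$, such that
\[
\|Tf\|_{L^p(\R^n)}\leq C\|f\|_{L^p(I)}\qquad\text{for all $\phi\in\Phi(\eta,N)$.}
\]
\end{theorem}

The perturbation $\psi$ may be unbounded and may oscillate at all spatial scales at once.

\subsection{Historical remarks}

H\"ormander \cite{Hormander} asked whether \eqref{main estimate} holds for all smooth phases when $p>2n/(n-1)$, and showed that it does for $n=2$. Stein \cite{Stein} proved it for $p\geq2(n+1)/(n-1)$. Bourgain \cite{Bourgain} found that in odd dimensions nothing better is true in general, and Bourgain and Guth \cite{BG} determined the general range in even dimensions. After work of Lee \cite{Lee}, the positive-definite case was settled by Guth, Hickman and Iliopoulou \cite{GHI}, whose article is the starting point of this one. Hickman and Iliopoulou \cite{HI} then treated all signatures. For $C^\infty$ phases, Theorem~\ref{main} is due to these authors.

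The $TT^*$ method behind Stein's theorem makes little use of spatial smoothness, but the arguments which go beyond his exponent use a great deal. In \cite{GHI,HI} the core curves of wave packets are approximated by polynomials so that B\'ezout's theorem applies, and the number of spatial derivatives required is unbounded as $\varepsilon\to0$. The first footnote of \cite{GHI} points out that the questions make sense at lower regularity. Mollification does not reduce Theorem~\ref{main} to the smooth case, since an approximation of a $C^1$ phase to accuracy $\lambda^{-1}$ may need second derivatives almost as large as $\lambda$. Related questions for wave equations with rough coefficients are studied in \cite{RS,Rough}.

Individual phases can behave better than Theorem~\ref{main} predicts. The restriction conjecture for the sphere and paraboloid follows from the local smoothing theorem of \cite{OpenAI}, and improvements under additional hypotheses on a smooth phase appear in \cite{GWZ,BHR}. Those hypotheses involve at least two spatial derivatives. The present article concerns the whole class of phases. It does not determine the exponent of an individual phase, nor does it address the conjecture of \cite{GWZ} on Bourgain's condition.

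\subsection{Multilinear estimates}

Let $v(\omega):=(-\A\omega,1)$. Functions $f_1,\dots,f_k$ on $I$ are \emph{$\nu$-transverse} if $|v(\omega_1)\wedge\dots\wedge v(\omega_k)|\geq\nu$ whenever $\omega_i\in\supp f_i$ for each $i$.

\begin{theorem}\label{klinear}
Let $2\leq k\leq n-m$, $\nu>0$ and
\[
p>\bar p(k):=2\cdot\frac{n+k-m}{n+k-m-2}.
\]
There exist $\eta>0$, $N$ and $C$, depending only on $n$, $p$ and $\nu$, such that
\[
\Big\|\prod_{i=1}^k|Tf_i|^{1/k}\Big\|_{L^p(\R^n)}\leq C\prod_{i=1}^k\|f_i\|_{L^2(I)}^{1/k}
\]
for all $\phi\in\Phi(\eta,N)$ and all $\nu$-transverse $f_1,\dots,f_k$.
\end{theorem}

For $m=0$ the exponent is that of the $k$-broad estimates of \cite{Guth,GHI}. Earlier $k$-linear results include \cite{Tao,Lee} for $k=2$ and \cite{BCT} for $k=n$. For extension operators, see \cite{Bejenaru2} for $k=n-1$, \cite{Temur} for $k=n-2$ and the preprint \cite{Endpoint} for general $k$. The point of Theorem~\ref{klinear} is that it holds for Lipschitz perturbations; no novelty is claimed for its smooth case.

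\subsection*{Structure of the article}
\begin{itemize}
\item Sharpness is discussed in \S\ref{necessary} and the method in \S\ref{features}.
\item In \S\ref{reductions}, Theorem~\ref{main} is reduced to Theorem~\ref{stable}.
\item Analytic and combinatorial tools are collected in \S\ref{analytic} and \S\ref{combinatorial}, and \S\ref{graphs} contains the main estimate over Lipschitz graphs.
\item Theorem~\ref{klinear} is proved in \S\ref{proof} and Theorem~\ref{stable} in \S\ref{linear}.
\end{itemize}
Apart from textbook facts, the only external result used for the upper bounds is the Bourgain--Demeter decoupling theorem, which enters in \S\ref{linear}.

\section{Necessary conditions}\label{necessary}

\subsection{The range of exponents}
For each $n$ and $m$ there is a smooth phase of index $m$ for which the $L^p$ norm of $T^\lambda$ grows like a positive power of $\lambda$ whenever $p<p(n,m)$: see \cite[\S2]{GHI} for the extreme values of $m$ and \cite{HI} in general. Hence $p(n,m)$ cannot be lowered in Theorem~\ref{main} or, by Lemma~\ref{reduction}, in Theorem~\ref{stable}.

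\subsection{The regularity}
It is not enough for $\phi$ to be Lipschitz in $z$ with H1) and H2) holding uniformly almost everywhere. Let $g(s)$ be the distance from $s$ to $\{0\}\cup\{1/\log j:j\geq3\}$, and put
\[
\phi(z;\omega):=\phi_0(g(z_1),\dots,g(z_n);\omega).
\]
Since $g'=\pm1$ almost everywhere, H1) and H2) hold uniformly for almost every $z$, with index $m$. For fixed $c>0$ and large $\lambda$, one has $g\leq c/\lambda$ on an interval of length comparable to $1/\log\lambda$ starting at the origin. If $a\geq0$ and $a(0;0)>0$, then $|T^\lambda1|$ is therefore bounded below on a set of measure comparable to $(\lambda/\log\lambda)^n$. Thus \eqref{main estimate} fails for every finite $p$.

\section{Key features of the analysis}\label{features}

Theorem~\ref{klinear} amounts to bounding the size of a discrete set $F$ on which all the $|Tf_i|$ are large. One may suppose that $f_i$ is supported very close to a point $\omega_i$, so that $Tf_i$ travels roughly in the direction $v_i:=v(\omega_i)$. Let $W$ be the span of $v_2,\dots,v_k$.

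\begin{enumerate}[1)]
\item \textbf{Counting one scale at a time.} The $L^2$ mass of $Tf_i$ on $F$ is controlled by a product $\ell_i$, over all scales, of the number of cubes meeting $F$ in a row parallel to $v_i$. Only approximate directions matter at each scale. This idea is in the spirit of the short proofs of the multilinear Kakeya and restriction theorems by Guth \cite{GuthShort} and Bejenaru \cite{Bejenaru1}.

\item \textbf{Lipschitz graphs in place of varieties.} By a Loomis--Whitney type count, a large part of $F$ is covered by about $\#F/(\ell_2\cdots\ell_k)$ graphs over $W$ of small slope.

\item \textbf{Dispersion transverse to the graphs.} For flat graphs and $\phi=\phi_0$, Plancherel's theorem along $W$ and the Stein--Tomas theorem across $W$ bound the mass of $Tf_1$ in terms of the number of graphs. Plancherel's theorem is unavailable on a rough graph. It is replaced by an exact factorisation of the kernel into sparse matrices, up to a Schur multiplier. The scheme is that of the fast Fourier transform \cite{CT} and the butterfly algorithm \cite{CDY}; a similar pairing of scales is used for the fractal uncertainty principle in \cite{DJ}.
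\end{enumerate}
The third step plays the r\^ole of the transverse equidistribution estimates of \cite{GHI}. It is the only point in the proof of Theorem~\ref{klinear} at which the index matters.

\section{Reductions}\label{reductions}

\subsection{Basic reductions}

\begin{lemma}\label{reduction}
Theorem~\ref{stable} implies Theorem~\ref{main}.
\end{lemma}

\begin{proof}
Let $p>p(n,m)$ and take $\eta,N$ from Theorem~\ref{stable}. Fix $(z_0;\omega_0)\in\supp a$, put $\Sigma(\omega):=\partial_z\phi(z_0;\omega)$ and write
\[
\phi(z;\omega)=\phi(z_0;\omega)+(z-z_0)\cdot\Sigma(\omega)+\psi_1(z;\omega),
\]
so that $\partial_z\psi_1(z_0;\cdot)=0$. Write the hypersurface $\Sigma$ as a graph over its tangent plane at $\omega_0$, diagonalise the Hessian and apply a parabolic dilation. This yields $\mathsf L\in\mathrm{GL}(n,\R)$ and a diffeomorphism $\Psi$ from a neighbourhood of $I^*$ into $\Omega$, with $\Psi(0)=\omega_0$, such that
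\[
\mathsf L\big(\Sigma(\Psi(\omega))-\Sigma(\omega_0)\big)=(\omega,h(\omega)),\qquad\|h-\tfrac12\A\omega\cdot\omega\|_{C^N(I^*)}\leq\eta/2 .
\]
Replace $(z;\omega)$ by $(z_0+\mathsf L^\top z;\Psi(\omega))$. Up to functions of $z$ alone and of $\omega$ alone, the phase becomes $\phi_0+\psi$. By continuity of the $\partial_z\partial^\alpha_\omega\psi_1$, the map $z\mapsto\psi(z;\cdot)\in C^N(I^*)$ is $\eta$-Lipschitz on a small closed ball about $0$. Extend it to $\R^n$ by composing with the nearest point projection onto that ball. Then $\phi_0(z;\omega)+\lambda\psi(z/\lambda;\omega)$ belongs to $\Phi(\eta,N)$ for every $\lambda$.

By a finite partition of unity, the amplitude may be assumed to be supported in the product of this ball with the interior of $I$. Expand it in a Fourier series in $\omega$. The coefficients decay rapidly, uniformly in $z$, so Theorem~\ref{stable} gives \eqref{main estimate}. The endpoint bound follows by interpolating with the trivial $L^2$ bound $O(\lambda^{n/2})$ and letting $p$ decrease to $p(n,m)$.
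\end{proof}

\subsection{Parabolic rescaling}

For $R\geq1$ let $\mu_R$ denote the measure $(1+|t|/R)^{-2}\ud x\ud t$.

\begin{lemma}\label{rescaling}
Let $\phi\in\Phi(\eta,N)$, where $N\geq2$ and $\eta$ is small in terms of $n$. Let $\omega_0+\sigma I\subseteq I$. There is a phase $\tilde\phi\in\Phi(C_n\eta,N)$, with operator $\tilde T$, such that
\[
\|Tf\|_{L^p(\mu_R)}\quad\text{and}\quad\sigma^{d-(d+2)/p}\|\tilde T\tilde f\|_{L^p(\mu_{\sigma^2R})}
\]
are comparable, with constants depending only on $n$, for all $f$ supported in $\omega_0+\sigma I$ and $R\geq\sigma^{-2}$. Here $\tilde f(\omega):=f(\omega_0+\sigma\omega)$.
\end{lemma}

\begin{proof}
Put $y:=x+t\A\omega_0+\partial_\omega\psi(z;\omega_0)$. By the contraction mapping principle, $z\mapsto(y,t)$ is a homeomorphism of $\R^n$ whose bi-Lipschitz constant depends only on $n$. With $\tilde z:=(\sigma y,\sigma^2t)$ one has
\[
\phi(z;\omega_0+\sigma\omega)=\phi(z;\omega_0)+\phi_0(\tilde z;\omega)+\tilde\psi(\tilde z;\omega),
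\]
where $\tilde\psi(\tilde z;\omega):=\psi(z;\omega_0+\sigma\omega)-\psi(z;\omega_0)-\sigma\partial_\omega\psi(z;\omega_0)\cdot\omega$. As $\omega_0+\sigma I^*\subseteq I^*$, Taylor's theorem gives
\[
\|\tilde\psi(\tilde z;\cdot)-\tilde\psi(\tilde z';\cdot)\|_{C^N(I^*)}\leq C_n\eta\sigma^2|z-z'|\leq C_n'\eta|\tilde z-\tilde z'| .
\]
The comparison of norms follows by changing variables.
\end{proof}

\section{Basic analytic preliminaries}\label{analytic}

\subsection{Conventions}
The following conventions are in force in \S\S\ref{analytic}--\ref{proof}. Fix $2\leq k\leq n-m$ and $\omega_1,\dots,\omega_k\in I$ such that the vectors $v_i:=v(\omega_i)$ satisfy $|v_1\wedge\dots\wedge v_k|\geq\nu$. Complete them to a basis $v_1,\dots,v_n$ by adding an orthonormal basis of their orthogonal complement. Distances, cubes and orthogonal projections in $\R^n$ will refer to the inner product which makes this basis orthonormal. It is equivalent to the usual one, with constants depending only on $n$ and $\nu$. Put
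\[
W:=\operatorname{span}\{v_2,\dots,v_k\},\qquad w:=k-1,\qquad s:=n-k-m=d-w-m\geq0 .
\]
A set is \emph{separated} if it is finite and its points are at mutual distance at least $n$.

Given a small $\varepsilon>0$, let $N:=\lceil4/\varepsilon\rceil$. Four further parameters are chosen in the order
\[
1\ll\kappa\ll\theta^{-1}\ll L\ll\eta^{-1},
\]
each large in terms of $n$, $\nu$, $\varepsilon$ and its predecessors, with $\kappa$ and $L$ integers. Constants denoted by $C$, or implied by $O(\cdot)$, depend only on $n$, $\nu$ and $N$. Those implied by $\lesssim$ may also depend on $\varepsilon$ and the four parameters. In an exponent, $O(\varepsilon)$ has a constant depending only on $n$. No constant depends on the $\omega_i$ or on $\phi\in\Phi(\eta,N)$.

\subsection{Gram matrices}
Let $\mathcal P$ be the space of real polynomials on $\R^d$ of degree less than $N$, with a fixed Euclidean norm. Let $P_z^i\in\mathcal P$ be the Taylor polynomial of $\phi(z;\cdot)$ at $\omega_i$ of degree $N-1$. Then
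\begin{equation}\label{Lipschitz}
\|P^i_z-P^i_{z'}-\phi_0(z-z';\cdot)\|\leq C\eta|z-z'| .
\end{equation}
Fix $\chi\in C_c^\infty(B(0,2))$ with $0\leq\chi\leq1$ and $\chi=1$ on $B(0,1)$, and define
\[
G_i(z,z'):=\int e^{i(P^i_z-P^i_{z'})(\omega)}\chi\Big(\frac{\omega-\omega_i}{\eta}\Big)\ud\omega .
\]
For finite $F\subset\R^n$ let $\Lambda_i(F)$ be the operator norm of $G_i|_{F\times F}$ on $\ell^2(F)$. This matrix has the form $SS^*$ for an operator $S\colon L^2\to\ell^2(F)$. Consequently $\Lambda_i$ is monotone and subadditive under unions, and
\begin{equation}\label{CS}
\big\|G_i|_{F\times F'}\big\|\leq\Lambda_i(F)^{1/2}\Lambda_i(F')^{1/2}.
\end{equation}
Let $\pi_i(x,t):=x+t\A\omega_i=\partial_\omega\phi_0(x,t;\omega_i)$. The kernel of $\pi_i$ is $\R v_i$, and $|\pi_i\zeta|$ is comparable to $\dist(\zeta,\R v_i)$.

\begin{lemma}\label{decay}
\begin{enumerate}[i)]
\item If $\dist(z-z',\R v_i)\geq\eta^{1/2}|z-z'|$, then $|G_i(z,z')|\lesssim(1+|z-z'|)^{-2n}$.
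\item If $F$ is separated and has diameter at most $\rho$, where $\rho\geq1$, then $\Lambda_i(F)\lesssim\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Lipschitz}, on the support of the amplitude the gradient of $P^i_z-P^i_{z'}$ is $\pi_i(z-z')+O(\eta|z-z'|)$, and all higher derivatives are $O(|z-z'|)$. Integration by parts gives i). For ii), cut $F$ into $O(\rho)$ pieces on each of which $t$ varies by at most $1$. Within a piece the hypothesis of i) holds whenever $|z-z'|\geq C$, so each piece has $\Lambda_i\lesssim1$ by Schur's test.
\end{proof}

\subsection{Schur multipliers}
For finite sets $Y,Y'$ and a function $b$ on $Y\times Y'$, let $\|b\|_{\mathrm M}$ be the norm of entrywise multiplication by $b$ on the space of operators $\ell^2(Y')\to\ell^2(Y)$. This norm is submultiplicative under pointwise products, so $\|e^{ib}\|_{\mathrm M}\leq e^{\|b\|_{\mathrm M}}$. Moreover, $\|b_1(z)b_2(z')\|_{\mathrm M}\leq\|b_1\|_\infty\|b_2\|_\infty$.

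\begin{lemma}\label{Schur}
Let $\mathcal U\subset\mathcal P$ be a ball and let $g$ be smooth on its closed concentric double $2\mathcal U$. If $u\colon Y\to\mathcal P$ and $u'\colon Y'\to\mathcal P$ are any maps with $u(z)-u'(z')\in\mathcal U$ for all $z,z'$, then
\[
\|g(u(z)-u'(z'))\|_{\mathrm M}\leq C_{\mathcal U}\|g\|_{C^{\dim\mathcal P+1}(2\mathcal U)},
\]
where $C_{\mathcal U}$ depends only on $\dim\mathcal P$ and the radius of $\mathcal U$.
\end{lemma}

\begin{proof}
Multiply $g$ by a smooth cutoff equal to $1$ on $\mathcal U$ and use Fourier inversion. Each function $e^{i\langle\xi,u(z)-u'(z')\rangle}$ has multiplier norm $1$.
\end{proof}

No regularity of $u$ or $u'$ is required, which is what allows rough phases and rough graphs to be treated together.

\section{Combinatorial preliminaries}\label{combinatorial}

\begin{definition}
A set $Y\subset\R^n$ is a \emph{$\theta$-graph} if $\dist(z-z',W)\leq\theta|z-z'|$ for all $z,z'\in Y$.
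\end{definition}

Let $D:=\lceil\sqrt n/\theta\rceil+1$, and use co-ordinates with respect to $v_1,\dots,v_n$.

\begin{lemma}\label{one scale}
Every non-empty $\mathcal A\subseteq\{1,\dots,L\}^n$ has a subset $\mathcal A'$, contained in one coset of $D\Z^n$, for which there are powers of two $b,J,\ell_2,\dots,\ell_k\in[1,4L^n]$ with the following properties.
\begin{enumerate}[i)]
\item $\#\mathcal A'=b\geq D^{-n}(C\log L)^{-C}\#\mathcal A$.
\item $\mathcal A'$ meets at most $J$ translates of $W$, and has at most $\ell_i$ points on any line parallel to $v_i$, for $2\leq i\leq k$.
\item $J\ell_2\cdots\ell_k\leq(C\log L)^Cb$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal A_0$ be the largest intersection of $\mathcal A$ with a coset of $D\Z^n$. By pigeonholing there are powers of two $\ell_i$ and $q_0$, and a set $\mathcal A_1\subseteq\mathcal A_0$ with $\#\mathcal A_1\geq\gamma\#\mathcal A_0$ for $\gamma:=(C\log L)^{-k}$, such that every $y\in\mathcal A_1$ satisfies
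\[
\ell_i/2<\#\big(\mathcal A_0\cap(y+\R v_i)\big)\leq\ell_i\quad(2\leq i\leq k),\qquad q_0/2<\#\big(\mathcal A_0\cap(y+W)\big)\leq q_0 .
\]
Thus $\mathcal A_1$ meets at most $2\#\mathcal A_0/\ell_i$ lines parallel to $v_i$ and at most $2\#\mathcal A_0/q_0$ translates of $W$.

Starting from $\mathcal A_1$, repeatedly delete all points on any line parallel to some $v_i$, $2\leq i\leq k$, which carries fewer than $\gamma\ell_i/4k$ surviving points. At most $\gamma\#\mathcal A_0/2$ points are deleted in total, so some point survives. From it, move through surviving points in the directions $v_2,\dots,v_k$ in turn. This produces at least $\prod_i(\gamma\ell_i/4k)$ distinct points in one translate of $W$. Hence $\ell_2\cdots\ell_k\leq(4k/\gamma)^kq_0$.

Let $J$ be the least power of two with $J\geq2\#\mathcal A_0/q_0$, let $b$ be the greatest power of two with $b\leq\#\mathcal A_1$, and let $\mathcal A'$ be any $b$ points of $\mathcal A_1$.
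\end{proof}

\begin{proposition}\label{tree}
Let $F$ be a non-empty separated set of diameter at most $R$, where $R\geq1$. There are $F'\subseteq F$ and powers of two $J,\ell_2,\dots,\ell_k\geq1$ such that:
\begin{enumerate}[i)]
\item $\#F'\gtrsim R^{-\varepsilon}\#F$ and $J\ell_2\cdots\ell_k\lesssim R^\varepsilon\#F'$;
\item $F'$ is a union of at most $J$ sets, each of which is a $\theta$-graph;
\item $\Lambda_i(F')\lesssim R^\varepsilon\ell_i$ for $2\leq i\leq k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Place $F$ in a half-open cube of side $L^M\lesssim R$ and subdivide $L$-adically. Cubes of side $L^j$ are said to have level $j$. Each cube of level $0$ contains at most one point of $F$.

The set is pruned at levels $j=1,\dots,M$ in turn. Suppose that all occupied cubes of level $j-1$ contain the same number of points. In each occupied cube of level $j$, apply Lemma~\ref{one scale} to the occupied children and discard those not selected. There are at most $(C\log L)^{k+1}$ possible tuples $(b,J,\ell_2,\dots,\ell_k)$. Keep only the cubes of level $j$ whose tuple $(b_j,J_j,\ell_{2,j},\dots,\ell_{k,j})$ accounts for the most points. All occupied cubes of level $j$ now contain the same number of points. As $L$ is large, at least a fraction $L^{-\varepsilon}$ of the points is retained, and $J_j\prod_i\ell_{i,j}\leq L^\varepsilon b_j$. Later stages delete only whole cubes of level at least $j$.

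The final set $F'$ has $\prod_jb_j$ points, so i) holds with $J:=\prod_jJ_j$ and $\ell_i:=\prod_j\ell_{i,j}$.

For ii), in each occupied cube of level $j$ assign distinct numbers from $\{1,\dots,J_j\}$ to the translates of $W$ which contain the centres of its occupied children. Label each point of $F'$ by the resulting sequence of $M$ numbers. Suppose that $z\neq z'$ have the same label and that their smallest common cube has level $j$. They lie in distinct children whose centres differ by a vector of $W\cap DL^{j-1}\Z^n$. Therefore
\[
\dist(z-z',W)\leq\sqrt nL^{j-1}\leq\theta(D-1)L^{j-1}\leq\theta|z-z'| .
\]

For iii), fix $i$ and let $\lambda_j$ be the maximum of $\Lambda_i(F'\cap Q)$ over cubes $Q$ of level $j$, so that $\lambda_0\lesssim1$. Sort the occupied children of $Q$ into rows parallel to $v_i$. By subadditivity, the block of $G_i$ belonging to one row has norm at most $\ell_{i,j}\lambda_{j-1}$. Points in different rows satisfy
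\[
\dist(z-z',\R v_i)\geq L^{j-1}\geq|z-z'|/(\sqrt nL).
\]
By Lemma~\ref{decay} and Schur's test, these entries form a matrix of norm at most some $c_0\lesssim1$. Hence $\lambda_j\leq\ell_{i,j}\lambda_{j-1}+c_0$, and so $\lambda_M\lesssim(M+1)\ell_i$.
\end{proof}

\section{Estimates over Lipschitz graphs}\label{graphs}

In this section $i=1$ and the index is dropped from $P^1_z$, $G_1$ and $\pi_1$. Since $W\perp v_1$, one has $|\pi\xi|\geq|\xi|/C$ for $\xi\in W$. Define a symmetric bilinear form on $W$ by
\[
\mathfrak B(\xi,\xi'):=\pi\xi\cdot\A\pi\xi' .
\]

\subsection{A single scale}

\begin{lemma}\label{sieve}
Let $(\xi_\alpha)$ and $(\xi'_\beta)$ be families in $W\cap B(0,C\kappa)$, each having at most $C$ members in any unit ball. The matrix $\big(e^{i\mathfrak B(\xi_\alpha,\xi'_\beta)/\kappa}\big)_{\alpha,\beta}$ has norm at most $C\kappa^{(w+m)/2}$.
\end{lemma}

\begin{proof}
Let $\mathsf M$ be the symmetric operator on $W$ representing $\mathfrak B$, so that $\|\mathsf M\|\leq C$. Let $H\subseteq\R^d$ be an eigenspace of $\A$ of dimension $d-m$. The space $W\cap\pi^{-1}H$ has codimension at most $m$ in $W$, and on it $\mathfrak B$ is definite with $|\mathfrak B(\xi,\xi)|\geq|\xi|^2/C$. By the min-max principle, all but at most $m$ eigenvalues of $\mathsf M$ have modulus at least $1/C$. Hence, for each $\beta$, there are at most $C\kappa^m$ indices $\beta'$ with $|\mathsf M(\xi'_\beta-\xi'_{\beta'})|\leq2$.

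Choose a Schwartz function $g$ on $W$ with $|g|\geq1$ on $B(0,C)$ and with spectrum in the unit ball. Given coefficients $c_\beta$, put
\[
u(\xi):=g(\xi/\kappa)\sum_\beta c_\beta e^{i\xi\cdot\mathsf M\xi'_\beta/\kappa}.
\]
The spectrum of $u$ lies in $B(0,C)$, so $\sum_\alpha|u(\xi_\alpha)|^2\leq C\|u\|_{L^2(W)}^2$. The spectra of the summands overlap at most $C\kappa^m$ times, so $\|u\|_{L^2(W)}^2\leq C\kappa^{w+m}\sum_\beta|c_\beta|^2$.
\end{proof}

\subsection{The interaction of two graphs}

\begin{proposition}\label{two graphs}
Let $\rho\geq1$ and let $Y,Y'$ be separated $\theta$-graphs with
\[
|z-z'-\rho v_1|\leq\theta\rho\qquad\text{for all $z\in Y$, $z'\in Y'$.}
\]
Then $\big\|G|_{Y\times Y'}\big\|\lesssim\rho^{-s/2+\varepsilon}$.
\end{proposition}

\begin{proof}
Both sets may be assumed non-empty, and then both have diameter at most $2\theta\rho$. The argument has four stages.

\subsubsection*{Stationary phase}
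The polynomial $p_*:=\phi_0(v_1;\cdot)$ has Hessian $\A$ and a critical point at $\omega_1$. Choose a ball $\mathcal U\subset\mathcal P$ about $p_*$, of small radius depending only on $n$ and $N$. Every $P\in2\mathcal U$ then has Hessian close to $\A$ on $B(\omega_1,1)$ and a unique critical point $\omega(P)$ there, which depends smoothly on $P$. Put $S(P):=P(\omega(P))$. Differentiating the equation $\nabla P(\omega(P))=0$ gives
\begin{equation}\label{Hessian}
D^2S(p_*)[P',P'']=-\nabla P'(\omega_1)\cdot\A\nabla P''(\omega_1).
\end{equation}
By stationary phase with parameters,
\[
\int e^{i\rho P(\omega)}\chi\Big(\frac{\omega-\omega_1}\eta\Big)\ud\omega=\rho^{-d/2}e^{i\rho S(P)}b_\rho(P)\qquad\text{for $P\in2\mathcal U$,}
\]
where each derivative of $b_\rho$ is $\lesssim1$ uniformly in $\rho\geq1$.

Let $u(z):=P_z/\rho$. By \eqref{Lipschitz}, $u(z)-u(z')=p_*+O(\theta)$ on $Y\times Y'$. Lemma~\ref{Schur} disposes of the factor $b_\rho$. Since $s=d-w-m$, it remains to prove that
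\begin{equation}\label{goal}
\big\|(e^{i\Theta(z,z')})_{z\in Y,z'\in Y'}\big\|\lesssim\rho^{(w+m)/2+\varepsilon},\qquad\Theta(z,z'):=\rho S(u(z)-u(z')).
\end{equation}

For $a,\alpha\in Y$ and $b,\beta\in Y'$ define
\[
\Delta(a,\alpha;b,\beta):=\Theta(\alpha,\beta)-\Theta(a,\beta)-\Theta(\alpha,b)+\Theta(a,b).
\]
With $u_r:=(1-r)u(a)+ru(\alpha)$ and $u'_{r'}:=(1-r')u(b)+r'u(\beta)$, one has
\begin{equation}\label{second difference}
\Delta(a,\alpha;b,\beta)=-\frac1\rho\int_0^1\!\!\int_0^1D^2S(u_r-u'_{r'})[P_\alpha-P_a,P_\beta-P_b]\ud r\ud r'.
\end{equation}
By convexity $u_r-u'_{r'}=p_*+O(\theta)$. Let $\Pi$ be the orthogonal projection onto $W$. Then \eqref{Lipschitz}, \eqref{Hessian} and the graph condition imply
\begin{equation}\label{bilinear}
\Delta(a,\alpha;b,\beta)=\rho^{-1}\mathfrak B\big(\Pi(\alpha-a),\Pi(\beta-b)\big)+O\big(\theta\rho^{-1}|\alpha-a||\beta-b|\big).
\end{equation}

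\subsubsection*{Splitting the phase}
Let $h$ be the least positive integer with $\kappa^h\geq\rho$, and for $0\leq j\leq h$ put
\[
r_j:=\rho\kappa^{j-h},\qquad r'_j:=\kappa^j,\qquad\text{so that}\quad r_{h-j}r'_j=\rho .
\]
Place $\Pi Y$ in a half-open cube of $W$ of side $r_h$ and subdivide it $\kappa$-adically. In each cell of side $r_j$ which meets $\Pi Y$, select one point of $Y$ projecting into it. Let $Y_j$ be the set of selected points. For $z\in Y$ let $z_j\in Y_j$ be the representative of its cell. The \emph{children} of $a\in Y_j$ are the $\alpha\in Y_{j-1}$ with $\alpha_j=a$. As $Y$ is a separated $\theta$-graph and $r_0\leq1$,
\[
z_0=z,\qquad|z-z_j|\leq Cr_j,\qquad\#Y_h=1 .
\]
Define $Y'_j$ and $z'_j$ in the same way, using the side lengths $r'_j$.

Telescoping $\Theta(z,z')-\Theta(z,z'_{h-1})$ along the points $z'_j$ gives the identity $\Theta=\Theta^\flat+\sum_{j=1}^{h-1}\mathcal R_j$, where
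\begin{align*}
\Theta^\flat(z,z')&:=\sum_{j=1}^h\Theta(z_{h-j},z'_{j-1})-\sum_{j=1}^{h-1}\Theta(z_{h-j},z'_j),\\
\mathcal R_j(z,z')&:=\Delta(z_{h-j},z;z'_j,z'_{j-1}).
\end{align*}

\subsubsection*{The remainder}
Apply \eqref{second difference} to $\mathcal R_j$ and expand $D^2S$ in a basis of $\mathcal P$. For fixed $r,r'$, the point $u_r$ depends only on $z$ and $u'_{r'}$ only on $z'$. Each term of the integrand is thus a product of three factors: a second partial derivative of $S$ evaluated at $u_r-u'_{r'}$, a function of $z$ bounded by $Cr_{h-j}$, and a function of $z'$ bounded by $Cr'_j$. Lemma~\ref{Schur} gives $\|\mathcal R_j\|_{\mathrm M}\leq Cr_{h-j}r'_j/\rho=C$. Consequently,
\begin{equation}\label{remainder}
\big\|e^{i(\Theta-\Theta^\flat)}\big\|_{\mathrm M}\leq e^{Ch},
\end{equation}
with $C$ independent of $\kappa$.

\subsubsection*{The factorisation}
For $1\leq j\leq h$ define
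\[
\mathcal M_j\colon\ell^2(Y_{h-j+1}\times Y'_{j-1})\to\ell^2(Y_{h-j}\times Y'_j)
\]
by
\[
\mathcal M_jg(\alpha,b):=c_j(\alpha,b)\sum_{\beta\text{ child of }b}e^{i\Theta(\alpha,\beta)}g(\alpha_{h-j+1},\beta),
\]
where $c_j(\alpha,b):=e^{-i\Theta(\alpha,b)}$ for $j<h$ and $c_h:=1$. The product $\mathcal M_h\cdots\mathcal M_1$ maps $\ell^2(Y')$ to $\ell^2(Y)$. Exactly one path contributes to its $(z,z')$ entry, namely the one through the pairs $(z_{h-j},z'_j)$. Its kernel is therefore $e^{i\Theta^\flat}$.

The operator $\mathcal M_j$ is a direct sum of blocks indexed by $(a,b)\in Y_{h-j+1}\times Y'_j$. The rows of a block are the children $\alpha$ of $a$, and its columns are the children $\beta$ of $b$. Up to unimodular factors on rows and columns, its entries are $e^{i\Delta(a,\alpha;b,\beta)}$. Write
\[
\Pi(\alpha-a)=r_{h-j}\xi_\alpha,\qquad\Pi(\beta-b)=r'_{j-1}\xi'_\beta .
\]
These points satisfy the hypotheses of Lemma~\ref{sieve}, and by \eqref{bilinear}
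\[
\Delta(a,\alpha;b,\beta)=\kappa^{-1}\mathfrak B(\xi_\alpha,\xi'_\beta)+O(\theta\kappa).
\]
The block has at most $\kappa^w$ rows and columns, so the error changes its norm by $O(\theta\kappa^{w+1})=O(1)$. Thus $\|\mathcal M_j\|\leq C\kappa^{(w+m)/2}$.

Together with \eqref{remainder}, this bounds the left-hand side of \eqref{goal} by $(C\kappa^{(w+m)/2})^h$. Since $\kappa^h\leq\kappa\rho$, the estimate \eqref{goal} follows once $\kappa^\varepsilon\geq C$.
\end{proof}

\subsection{Unions of graphs}

The next bound is proved by the dyadic argument of Tomas \cite{Tomas}, with graphs in place of points.

\begin{proposition}\label{many graphs}
Let $F$ be a separated set of diameter at most $R$, where $R\geq1$. If $F$ is a union of at most $J$ sets, each a $\theta$-graph, then $\Lambda_1(F)\lesssim R^{2\varepsilon}J^{2/(s+2)}$.
\end{proposition}

\begin{proof}
The graphs may be taken disjoint. Let $\rho_0:=J^{2/(s+2)}$ and take nested dyadic grids of sides $\rho_j:=2^j\rho_0$, $j\geq0$. Two cubes of side $\rho_j$ are \emph{near} if their centres are within $\theta^{-2}\rho_j$ of each other. Parents of near cubes are near. Hence $F\times F$ is partitioned by products $Q\times Q'$ of two kinds: near cubes of side $\rho_0$, and cubes of equal side which are not near but have near parents. Each cube occurs in $\lesssim1$ of these products, and $\lesssim\log(2R)$ generations contribute. It therefore suffices to bound each block of $G$ by a constant multiple of $R^\varepsilon\rho_0$.

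For the first kind this follows from \eqref{CS} and Lemma~\ref{decay} ii). For the second, let $\zeta$ be the difference of the centres. Then $\theta^{-2}\rho_j<|\zeta|\leq3\theta^{-2}\rho_j$, and $z-z'=\zeta+O(\theta^2|\zeta|)$ on $Q\times Q'$.

If $\dist(\zeta,\R v_1)\geq\theta|\zeta|/10$, the block has norm $\lesssim1$ by Lemma~\ref{decay} i). Otherwise, after exchanging $Q$ and $Q'$ if necessary, $|z-z'-\rho v_1|\leq\theta\rho$ on $Q\times Q'$ with $\rho:=|\zeta\cdot v_1|$. For a non-empty block, $\rho_0\leq\rho\leq2R$. The block is an array of at most $J\times J$ matrices, to each of which Proposition~\ref{two graphs} applies. Its norm is thus
\[
\lesssim J\rho^{-s/2+\varepsilon}\lesssim R^\varepsilon J\rho_0^{-s/2}=R^\varepsilon\rho_0 .\qedhere
\]
\end{proof}

\section{Proof of the $k$-linear estimate}\label{proof}

\begin{proposition}\label{level sets}
Let $f_1,\dots,f_k$ be $\nu$-transverse with $\|f_i\|_2\leq1$, and let $\phi\in\Phi(\eta,N)$. Suppose that $|Tf_i|\geq a_i>0$ for all $i$ on a set $Z$ of $X\geq1$ points in a translate of the standard lattice $\Z^n$. Then
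\[
(Xa_1^2)^{1+s/2}\prod_{i=2}^k(Xa_i^2)\lesssim X^{1+O(\varepsilon)} .
\]
\end{proposition}

\begin{proof}
\emph{Localisation in frequency.} Put $\delta:=\eta X^{-\varepsilon}/2$ and cut $I$ into $\lesssim X^{d\varepsilon}$ cubes of diameter at most $\delta$. By pigeonholing there are restrictions $g_i$ of $f_i$ to such cubes, and $Z_1\subseteq Z$, with
\[
\#Z_1\gtrsim X^{1-O(\varepsilon)},\qquad|Tg_i|\gtrsim X^{-O(\varepsilon)}a_i\quad\text{on $Z_1$.}
\]
Choose $\omega_i\in\supp g_i$ and adopt the conventions of \S\ref{analytic}. After passing to a fixed proportion of $Z_1$, this set may be assumed separated.

\emph{Localisation in space.} This step is a simple form of the sparse decomposition of \cite{TaoRemoval}. Join two points of $Z_1$ if their distance is at most $X^2$. Each connected component $F$ has diameter at most $R:=X^3$. Apply Proposition~\ref{tree} to every component. There are $\lesssim(\log2X)^k$ possible tuples $(J,\ell_2,\dots,\ell_k)$. Retain the sets $F'$ whose tuple accounts for the most points, and let $Z_2$ be their union. Then
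\begin{equation}\label{count}
\#Z_2\gtrsim X^{1-O(\varepsilon)},\qquad J\ell_2\cdots\ell_k\lesssim X^{1+O(\varepsilon)} .
\end{equation}
By Propositions~\ref{tree} and~\ref{many graphs}, each retained set satisfies
\begin{equation}\label{Lambdas}
\Lambda_1(F')\lesssim X^{O(\varepsilon)}J^{2/(s+2)},\qquad\Lambda_i(F')\lesssim X^{O(\varepsilon)}\ell_i\quad(2\leq i\leq k).
\end{equation}

\emph{Comparison with the polynomial phase.} It is claimed that
\begin{equation}\label{claim}
\sum_{z\in Z_2}|Tg_i(z)|^2\lesssim1+\max_{F'}\Lambda_i(F').
\end{equation}
Let $\chi_\delta(\omega):=\chi((\omega-\omega_i)/\delta)$ and $T_ig(z):=\int e^{i\phi(z;\omega)}\chi_\delta^{1/2}g\ud\omega$, so that $T_ig_i=Tg_i$. The kernel of $T_iT_i^*$ obeys
\begin{equation}\label{crude}
\Big|\int e^{i(\phi(z;\omega)-\phi(z';\omega))}\chi_\delta(\omega)\ud\omega\Big|\leq C|z-z'|^{-1/2}.
\end{equation}
Indeed, write $z-z'=(x,t)$ and let $c=c(n)>0$ be small. If $|t|\geq c|x|$, the second derivative of the phase in the first co-ordinate of $\omega$ has modulus at least $|z-z'|/C$, and van der Corput's lemma applies. Otherwise some first partial derivative has modulus at least $|z-z'|/C$ and the second derivatives are $O(|z-z'|)$, so one integration by parts suffices. Both arguments use only the variation of $\chi_\delta$ along lines, which is bounded.

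By \eqref{crude}, the entries of $T_iT_i^*$ between different components are $O(1/X)$, and so form a matrix of norm $O(1)$. Now fix one set $F'$ and a point $z_*\in F'$. Taylor's theorem, applied to $\psi(z;\cdot)-\psi(z_*;\cdot)$, shows that for $z\in F'$ and $\omega\in\supp\chi_\delta$,
\[
\phi(z;\omega)=P^i_z(\omega)+\big(\phi(z_*;\omega)-P^i_{z_*}(\omega)\big)+O(R\delta^N).
\]
The middle term depends only on $\omega$, and $R\delta^N\leq X^{-1}$ because $N\varepsilon\geq4$. Also $\chi_\delta\leq\chi((\cdot-\omega_i)/\eta)$. Hence $\|T_i\|_{L^2\to\ell^2(F')}\leq\Lambda_i(F')^{1/2}+C$, which proves \eqref{claim}.

The left-hand side of \eqref{claim} is $\gtrsim X^{1-O(\varepsilon)}a_i^2$. By \eqref{Lambdas}, therefore,
\[
(Xa_1^2)^{1+s/2}\lesssim X^{O(\varepsilon)}J,\qquad Xa_i^2\lesssim X^{O(\varepsilon)}\ell_i\quad(2\leq i\leq k).
\]
Multiply these inequalities and use \eqref{count}.
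\end{proof}

\begin{proof}[Proof (of Theorem~\ref{klinear})]
Normalise so that $\|f_i\|_2=1$; then $|Tf_i|\leq1$, and $p$ may be assumed finite. Put $q:=k+s/2=(n+k-m)/2$, so that $\bar p(k)=2q/(q-1)$. Apply Proposition~\ref{level sets} with each $f_i$ in turn in the first position and take the geometric mean. With $a:=\prod_ia_i^{1/k}$, the result is $(Xa^2)^q\lesssim X^{1+O(\varepsilon)}$.

Fix $p_1$ with $\bar p(k)<p_1<p$. If $\varepsilon$ is small enough, it follows that $X\lesssim a^{-p_1}$. Summing over dyadic values $a_i\leq1$ of the $|Tf_i|$ gives
\[
\sum_{z\in z_0+\Z^n}\prod_{i=1}^k|Tf_i(z)|^{p/k}\lesssim\sum_{a_1,\dots,a_k}\prod_{i=1}^ka_i^{(p-p_1)/k}\lesssim1 .
\]
Integrate over $z_0\in[0,1)^n$.
\end{proof}

\section{Going from $k$-linear to linear estimates}\label{linear}

The last step is the broad--narrow method of Bourgain and Guth \cite{BG}, combined with decoupling as in \cite{Guth,GHI,HI}. It is given in full to show that no further spatial regularity is needed. The conventions of \S\ref{analytic} are now dropped, and constants $C$ depend only on $n$ and $p$.

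Let $k:=\lfloor n/2\rfloor+1$. Then $2\leq k\leq n-m$ and $\bar p(k)=p(n,m)$. Put $\beta:=\frac12-\frac1p$. By interpolation with the trivial $L^\infty$ bound, it suffices to prove Theorem~\ref{stable} when
\begin{equation}\label{beta}
\frac1{n+k-m}<\beta<\frac1k .
\end{equation}
Let $K$ be a large integer and tile $I$ by cubes $\tau$ of side $K^{-1}$, called \emph{caps}. Write $f_\tau:=f\mathbf 1_\tau$, and let $E$ be the operator with phase $\phi_0$.

\subsection{Narrow decoupling}

The following case of the theorem of Bourgain and Demeter \cite{BD} is needed. Suppose that $u_j\in L^p(\R^{e+1})$ have spectra in the $O(K^{-2})$-neighbourhood of a bounded piece of the elliptic paraboloid, above boundedly overlapping balls of radius $O(K^{-1})$. If $2\leq p\leq2(e+2)/e$, then
\[
\Big\|\sum_ju_j\Big\|_p\leq C_\varepsilon K^\varepsilon\Big(\sum_j\|u_j\|_p^2\Big)^{1/2}.
\]

\begin{lemma}\label{narrow}
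Let $\mathcal T$ be a set of caps whose centres lie within $C/K$ of an affine subspace of dimension $k-2$. Let $M\geq1$ and $w_K(z):=(1+|z|/K^2)^{-M}$. Then
\[
\Big\|\sum_{\tau\in\mathcal T}Eg_\tau\Big\|_{L^p(B(0,K^2))}\leq C_{\varepsilon,M}K^{(k-2+m)\beta+\varepsilon}\Big(\sum_{\tau\in\mathcal T}\|Eg_\tau\|_{L^p(w_K)}^p\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
Multiply each $Eg_\tau$ by $\zeta(z/K^2)$, where $\zeta$ is a Schwartz function with compact spectrum and $|\zeta|\geq1$ on the unit ball. Let $V$ be the linear space parallel to the given subspace and let $H$ be an eigenspace of $\A$ of dimension $d-m$. Choose $V_1\subseteq V\cap H$ of dimension $e:=\max\{k-2-m,0\}$. For $\omega=(\omega',\omega'')\in V_1\times V_1^\perp$ one has
\[
\A\omega\cdot\omega=\pm|\omega'|^2+\A\omega''\cdot\omega'' .
\]

Group the caps according to the cube of a $K^{-1}$-grid in $V_1^\perp$ which contains the $\omega''$-co-ordinate of their centre. There are $O(K^{k-2-e})$ groups, and in the variable $\omega''$ their spectra lie in boundedly overlapping cubes. By interpolation between $L^2$ and $L^\infty$, the groups decouple in $\ell^p$ with constant $CK^{2(k-2-e)\beta}$.

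Each group has $O(K^e)$ caps, and on them $\A\omega''\cdot\omega''$ agrees with an affine function up to $O(K^{-2})$. Remove this function by a modulation and a shear, and freeze the variable $x''$. Since $\beta\leq1/(e+2)$, the Bourgain--Demeter theorem and H\"older's inequality decouple the group in $\ell^p$ with constant $C_\varepsilon K^{e\beta+\varepsilon}$; for $e=0$ this is trivial. It remains to note that $2(k-2)-e\leq k-2+m$.
\end{proof}

\subsection{Applying the Bourgain--Guth method}

For $\ell\in\Z^d$ put $f^\ell(\omega):=e^{i\ell\cdot\omega}f(\omega)$.

\begin{proposition}\label{one step}
For every $K$ there exist $\eta_K>0$, $N_K$ and $C_K$ such that, for all $\phi\in\Phi(\eta_K,N_K)$, $R\geq K^2$ and $\varepsilon>0$,
\[
\|Tf\|_{L^p(\mu_R)}\leq C_K\|f\|_p+C_\varepsilon K^{(k-2+m)\beta+\varepsilon}\sup_{\ell\in\Z^d}\Big(\sum_\tau\|Tf^\ell_\tau\|^p_{L^p(\mu_R)}\Big)^{1/p}.
\]
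The constant $C_\varepsilon$ does not depend on $K$.
\end{proposition}

\begin{proof}
Let $N_0:=n^2$. Take $\eta_K\leq K^{-2}$ and $N_K\geq N_0$ for which Theorem~\ref{klinear} holds with $\nu:=K^{-(k-1)}$. Cover $\R^n$ by boundedly overlapping balls $B$ of radius $K^2$, with centres $z_B$, and put
\[
E_Bf(z):=E\big(e^{i\phi(z_B;\cdot)}f\big)(z-z_B),\qquad\gamma_\ell:=(1+|\ell|)^{-N_0}.
\]
Any $b\in C^{N_0}(I^*)$ can be written on $I$ as $\sum_\ell b_\ell e^{i\ell\cdot\omega}$ with $|b_\ell|\leq C\gamma_\ell\|b\|_{C^{N_0}}$. Applying this to $e^{i(\phi(z;\cdot)-\phi(z';\cdot))}$ gives
\begin{equation}\label{constant}
|Tf(z)|\leq CK^{2N_0}\sum_\ell\gamma_\ell|Tf^\ell(z')|\qquad\text{for $z,z'\in B$.}
\end{equation}
Applying it to $e^{\pm i(\psi(z;\cdot)-\psi(z_B;\cdot))}$ gives
\begin{equation}\label{freeze}
|Tf(z)|\leq C\Big(1+\frac{|z-z_B|}{K^2}\Big)^{N_0}\sum_\ell\gamma_\ell|E_Bf^\ell(z)|\qquad\text{for $z\in\R^n$,}
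\end{equation}
together with the same inequality with $T$ and $E_B$ exchanged.

Fix $B$, and let $c_\tau:=\sup_B|Tf_\tau|$ and $c_*:=\max_\tau c_\tau$. Call $\tau$ \emph{large} if $c_\tau\geq K^{-d-2N_0}c_*$. Choose centres $\omega_1,\dots,\omega_k$ of large caps $\tau_1,\dots,\tau_k$ so that each $\omega_{j+1}$ maximises the distance $h_j$ to the affine span of $\omega_1,\dots,\omega_j$. Then $h_1\geq\dots\geq h_{k-1}$. Let $C_1$ be a large dimensional constant.

\emph{Broad balls: $h_{k-1}>C_1/K$.} In a Gram--Schmidt basis, the matrix with columns $\omega_{j+1}-\omega_1$ is triangular, and its $j$th row is bounded by its diagonal entry $h_j$. Its least singular value is therefore at least $h_{k-1}/C$. This value remains at least $1/K$ when the $\omega_j$ vary in their caps, so $f_{\tau_1},\dots,f_{\tau_k}$ are $\nu$-transverse. By \eqref{constant}, for $z\in B$,
\[
|Tf(z)|\leq K^{C}\prod_{i=1}^kc_{\tau_i}^{1/k}\leq CK^{C}\sum_{\ell_1,\dots,\ell_k}\prod_{i=1}^k\gamma_{\ell_i}^{1/k}|Tf_{\tau_i}^{\ell_i}(z)|^{1/k}.
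\]
The coefficients are summable because $N_0/k>d$. Summing over transverse tuples of caps and applying Theorem~\ref{klinear}, the $L^p$ norm of $Tf$ over the union of the broad balls is at most $C_K\|f\|_2\leq C_K\|f\|_p$.

\emph{Narrow balls: $h_{k-1}\leq C_1/K$.} The caps which are not large contribute at most $K^{-2N_0}c_*$ on $B$. By \eqref{constant} this is at most $C\sum_\ell\gamma_\ell|Tf^\ell_{\tau_*}(z)|$ for all $z\in B$, where $c_{\tau_*}=c_*$. The large caps satisfy the hypothesis of Lemma~\ref{narrow}. For their sum, pass from $T$ to $E_B$ by \eqref{freeze}, apply the lemma with $M:=pN_0+n+3$, and pass back. The outcome is
\[
\|Tf\|^p_{L^p(B)}\leq C_\varepsilon^pK^{p((k-2+m)\beta+\varepsilon)}\sum_{\ell,\ell'}\gamma_\ell\gamma_{\ell'}\sum_\tau\int\frac{|Tf_\tau^{\ell+\ell'}(z)|^p}{(1+|z-z_B|/K^2)^{n+3}}\ud z .
\]
As $R\geq K^2$, the ratio of the densities of $\mu_R$ at $z_B$ and at $z$, in either order, is at most $(1+|z-z_B|/K^2)^2$. Multiply by the density at $z_B$ and sum over the narrow balls.
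\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof (of Theorem~\ref{stable})]
Since $d-2n/p=2n\beta-1$ and $2n-k+2\geq n+k$, it follows from \eqref{beta} that
\[
\vartheta:=\Big(d-\frac{2n}p\Big)-(k-2+m)\beta=(2n-k+2-m)\beta-1>0 .
\]
Take $\varepsilon:=\vartheta/2$, and let $K$ be large in terms of $n$ and $p$. Put $N:=N_K$ and $\eta:=\eta_K/C_n$, with $C_n\geq1$ as in Lemma~\ref{rescaling}. Fix $\phi\in\Phi(\eta,N)$ and $R:=K^{2M}$ with $M\in\mathbb N$.

For $0\leq j\leq M$ let $\mathcal C_j$ be the least constant such that
\[
\|Tf\|_{L^p(\mu_R)}\leq\mathcal C_jK^{-j(d-2n/p)}\|f\|_p
\]
for all $f$ supported in a $K$-adic subcube of $I$ of side $\sigma=K^{-j}$. Lemma~\ref{rescaling} is always applied to the original phase $\phi$. Every rescaled phase thus lies in $\Phi(\eta_K,N_K)$, and the Lipschitz constants do not accumulate. Note also that $\|\tilde f\|_p=\sigma^{-d/p}\|f\|_p$.

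For $j<M$, rescale, apply Proposition~\ref{one step} with $\sigma^2R\geq K^2$ in place of $R$, and undo the rescaling. Since $\sum_\tau\|f_\tau^\ell\|_p^p=\|f\|_p^p$, this gives
\[
\mathcal C_j\leq CC_K+CC_\varepsilon K^{-\vartheta/2}\mathcal C_{j+1}\leq CC_K+\tfrac12\mathcal C_{j+1}.
\]

For $j=M$ the rescaled measure is $\mu_1$. Fix $t$ and insert in $\tilde T$ a smooth cutoff equal to $1$ on $I$. By integration by parts, the kernel of $\tilde T\tilde T^*$ on the slice $\R^d\times\{t\}$ is $O((1+|x-x'|)^{-d-1})$. Hence $\|\tilde T\tilde f(\cdot,t)\|_2\leq C\|\tilde f\|_2$. Together with $\|\tilde T\tilde f\|_\infty\leq\|\tilde f\|_2$, this yields $\|\tilde T\tilde f\|_{L^p(\mu_1)}\leq C\|\tilde f\|_p$, so $\mathcal C_M\leq C$.

It follows that $\mathcal C_0\leq2CC_K+C$, independently of $M$. Letting $M\to\infty$ completes the proof.
\end{proof}

\end{document}
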